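\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\E}{{\mathbf E}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zd}{{\mathbb Z}^d}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Side}{\mathrm{Side}}

\begin{document}

\title[The critical random quantum Ising model is not magnetized]
{The critical random transverse-field Ising model is not magnetized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bj\"ornberg showed that the ground state of the transverse-field Ising model on $\Zd$ has no spontaneous magnetization at its critical point. His proof uses reflection positivity in space, which disorder destroys. We prove the same statement for the random transverse-field Ising model in every dimension $d\geq 2$. The couplings and fields are independent, and their logarithms are assumed to have bounded densities and finite moments. The disorder may be arbitrarily weak or strong. We also show that magnetization is equivalent to long range order in imaginary time in the free state. For $d\geq 3$ we show that the averaged critical correlations decay at least like a power of the distance in space and a power of the logarithm in time.
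\end{abstract}

\maketitle

\section{Introduction and main results}

The transverse-field Ising model is the basic example of a system with a quantum phase transition. Each site $x$ of a finite set $V\subset\Zd$ carries a copy of $\mathbb C^2$, on which act the Pauli matrices
\[
Z_x=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X_x=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Given couplings $J_e>0$ on the nearest neighbor edges, fields $h_x>0$ on the sites and a parameter $\gamma>0$, the Hamiltonians with free and plus boundary conditions are
\[
H_V=-\sum_{e=\{x,y\}\subset V}J_eZ_xZ_y-\gamma\sum_{x\in V}h_xX_x,
\qquad
H_V^+=H_V-\sum_{x\in V}b_x^VZ_x,
\]
where $b_x^V$ is the sum of $J_e$ over the edges from $x$ to $\Zd\setminus V$. By the Perron--Frobenius theorem they have unique normalized positive ground states $\psi_V$ and $\psi_V^+$. The \emph{spontaneous magnetization} at $x$ is the decreasing limit
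\[
m_x:=\lim_{V\uparrow\Zd}m_x^V,\qquad m_x^V:=(\psi_V^+,Z_x\psi_V^+).
\]
It is nonincreasing and left-continuous in $\gamma$. When $J$ and $h$ are constant, $m_0$ is positive below a critical value of $\gamma$ and zero above it. Bj\"ornberg and Grimmett \cite{BjG} proved that this transition is sharp; see also Crawford and Ioffe \cite{CI}. What happens at the critical value was decided by Bj\"ornberg \cite{Bj}, who adapted the argument of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} for the classical model.

\begin{theorem}[Bj\"ornberg]\label{thm:Bj}
Let $d\geq2$ and let $J$ and $h$ be constant. Then $m_0=0$ at the critical value.
\end{theorem}

\noindent An essential input in \cite{ADS} and \cite{Bj} is the infrared bound, which comes from reflection positivity in the space directions.

In the \emph{random transverse-field Ising model} the variables $J_e$ and $h_x$ are independent, with one law for the couplings and one for the fields. We write $\P$ and $\E$ for probability and expectation over these variables, and put
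\[
M(\gamma):=\E[m_0],\qquad \gamma_c:=\sup\{\,\gamma:\:M(\gamma)>0\,\}.
\]
The rigorous study of the model goes back to Campanino, Klein and Perez \cite{CKP}, Aizenman, Klein and Newman \cite{AKN} and Klein \cite{Klein}. Their work gives $0<\gamma_c<\infty$ for $d\geq2$ under logarithmic moment conditions. Fisher \cite{Fisher} analyzed the case $d=1$, which reduces to free fermions, and found a continuous transition governed by an infinite randomness fixed point. Numerical renormalization by Motrunich, Mau, Huse and Fisher \cite{MMHF} and by Kov\'acs and Igl\'oi \cite{KI} predicts the same picture for $d\geq2$. In particular, $M(\gamma_c)$ should vanish, and averaged critical correlations should decay like a power of the distance in space and like a power of $\log t$ in imaginary time $t$.

As far as we know, it has remained open whether $M(\gamma_c)=0$ in any dimension $d\geq2$. There is no infrared bound in the presence of disorder. The rounding theorem of Aizenman and Wehr \cite{AW}, extended to quantum systems by Aizenman, Greenblatt and Lebowitz \cite{AGL}, is limited here to $d\leq2$, and it concerns the observables to which the disorder couples, not $Z_x$. The corresponding problem for Bernoulli percolation was recently solved through the inequality conjectured by Kozma and Nitzan \cite{KN} (see \cite{BR}), and again by Wu and Yang \cite{WY}. Jiang, Lang and Sun \cite{JLS} extended that inequality to random-cluster models with fixed edge weights, but their result does not address averages over a random environment.

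Throughout the paper we assume:
\begin{itemize}
\item[(A)] $\log J_e$ and $\log h_x$ have finite moments of all orders, and have densities bounded by some $\kappa<\infty$.
\end{itemize}
This includes the usual choice of uniform distributions, on $[0,1]$ or on any other interval, as well as exponential and log-normal laws. It does not include laws with atoms.

With $E_V$ the lowest eigenvalue of $H_V$, define for $t\geq0$
\[
G_V(x,y;t):=\bigl(Z_x\psi_V,\,e^{-t(H_V-E_V)}Z_y\psi_V\bigr),\qquad A_V(x;t):=G_V(x,x;t).
\]
These increase with $V$, and we denote their limits by $G(x,y;t)$ and $A(x;t)$. They are nonincreasing in $t$, so $A(x;\infty)$ is also well defined. We begin with a version of the criterion of \cite{ADS,Bj} for the disordered model. It says that the magnetization can be detected in the free state.

\begin{theorem}\label{thm:crit}
For every $\gamma>0$, almost surely,
\[
\tfrac16\,m_0^4\leq A(0;\infty)\leq m_0^2.
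\]
\end{theorem}

In three or more dimensions we obtain upper bounds of the predicted form. The exponents are far from optimal. Let $B_R:=[-R,R]^d\cap\Zd$.

\begin{theorem}\label{thm:decay}
Let $d\geq3$ and $\gamma=\gamma_c\in(0,\infty)$. There is $C<\infty$ such that for all $t\geq2$ and $R\geq1$,
\[
\E[A(0;t)]\leq C(\log t)^{-1/18},\qquad
\frac1{|B_R|^2}\sum_{x,y\in B_R}\E[G(x,y;0)]\leq CR^{-1/40}.
\]
\end{theorem}

Our main result is the counterpart of Theorem~\ref{thm:Bj}.

\begin{theorem}\label{thm:main}
Let $d\geq2$. If $M(\gamma)>0$, then $M(\gamma')>0$ for some $\gamma'>\gamma$. In particular $M(\gamma_c)=0$, and $M$ is continuous at $\gamma_c$.
\end{theorem}

The mechanism is as follows. Spins that stay ordered for a time $t$ are locked together if they lie within distance about $\log t$ of each other. If $N$ spins are locked together, each of their fields has an influence of order one on the logarithm of their common lifetime. This logarithm therefore fluctuates by at least $\sqrt N\approx(\log t)^{d/2}$. For $d\geq3$ it is then unlikely to lie between $\log t$ and $2\log t$, uniformly in $\gamma$. The case $d=2$ is borderline. There we enlarge the locking distance by means of a finite space-time condition, of the kind introduced by Bezuidenhout and Grimmett \cite{BG} for the contact process. A bound on the loss of order from one scale to the next, summable uniformly in the parameter, is also the basis of \cite{WY}, although the estimates there are different.

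Section 2 collects the correlation inequalities that we need. Theorems~\ref{thm:crit} and \ref{thm:decay} are proved in Section 3, and Theorem~\ref{thm:main} in Section 4.

\section{Some preliminaries}

We will obtain inequalities for the quantum model from inequalities for classical Ising ferromagnets. Consider first spins $\sigma_v=\pm1$ on a finite graph with nonnegative couplings and fields, and write $\sigma_S=\prod_{v\in S}\sigma_v$. Griffiths' inequalities (see \cite{Gin}) state that $\av{\sigma_S}\geq0$ and $\av{\sigma_S\sigma_{S'}}\geq\av{\sigma_S}\av{\sigma_{S'}}$. Hence correlations increase when couplings or fields are increased, and when spins are frozen to $+1$.

In zero field, any four vertices, not necessarily distinct, satisfy
\begin{equation}\label{eq:gin}
\av{\sigma_a\sigma_b\sigma_u\sigma_v}-\av{\sigma_a\sigma_b}\av{\sigma_u\sigma_v}
\geq\av{\sigma_a\sigma_u}\av{\sigma_v\sigma_b}-\av{\sigma_a\sigma_v}\av{\sigma_u\sigma_b}.
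\end{equation}
This is a case of the inequalities of Ginibre \cite{Gin} and Lebowitz \cite{Leb}. To check it, take an independent copy $\sigma'$ and put $\tau_v=\sigma_v\sigma'_v$. The difference of the two sides is the expectation of $\sigma_a\sigma_b\sigma_u\sigma_v(1-\tau_u\tau_v)(1-\tau_v\tau_b)$. Given $\tau$, the spins $\sigma$ form a ferromagnet, so this expectation is nonnegative.

The GHS inequality \cite{GHS} states that all second derivatives of $\av{\sigma_a}$ with respect to nonnegative fields $(k_u)$ are nonpositive. So $\av{\sigma_a}$ is at most the sum of the magnetizations produced by each field alone. A single field $k_u$ produces $\tanh(k_u)\av{\sigma_a\sigma_u}_0$, where the subscript denotes zero field. This gives the following form of the Simon--Lieb inequality \cite{Simon,Lieb}:
\begin{equation}\label{eq:ghs}
\av{\sigma_a}\leq\sum_u\min(1,k_u)\av{\sigma_a\sigma_u}_0.
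\end{equation}

Now we describe the space-time representation. Fix $\eps>0$ and an even integer $\ell$, and put $\beta=\eps\ell$ and $\VV=V\times(\Z/\ell\Z)$. Give each copy of an edge $e\subset V$ the coupling $\eps J_e$, and give the edge from $(x,i)$ to $(x,i+1)$ the coupling $K_x$ defined by
\[
\tanh K_x=e^{-2\eps\gamma h_x}.
\]
From now on $\av\cdot$ denotes the zero field Ising model on $\VV$, and $\av\cdot^+$ the model with field $\eps b_x^V$ at each $(x,i)$. By the Lie--Trotter formula (see \cite{CKP,AKN}),
\[
\av{\sigma_{x,0}\sigma_{y,\lfloor t/\eps\rfloor}}\to G_V(x,y;t),\qquad\av{\sigma_{x,0}}^+\to m_x^V
\]
when first $\eps\to0$ with $\beta$ fixed and then $\beta\to\infty$. The analogous statement holds for the plus two-point function. We refer to this as \emph{passing to the limit}. Since the ground states are simple, $G_V$ and $m_x^V$ are smooth functions of the parameters.

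The correlations are monotone in the time separation:
\begin{equation}\label{eq:mms}
\av{\sigma_{y,0}\sigma_{x,j}}\geq\av{\sigma_{y,0}\sigma_{x,j+1}},\qquad 0\leq j<\ell/2.
\end{equation}
This is the inequality of Messager and Miracle-Sol\'e \cite{MMS}, and it needs only the reflection $\theta(x,i)=(x,2j+1-i)$. Indeed, given the products $\tau_v=\sigma_v\sigma_{\theta v}$, the spins at times $j-\ell/2<i\leq j$ form a ferromagnet, so $\av{\sigma_{y,0}\sigma_{x,j}(1-\tau_{x,j})}\geq0$.

\begin{prop}\label{prop:basic}
The function $G_V(x,y;t)$ takes values in $[0,1]$ and is symmetric in $x,y$. It is nondecreasing in $V$ and in each $J_e$, and nonincreasing in $t$, in $\gamma$ and in each $h_x$. Moreover,
\begin{align}
G_V(x,z;s+t)&\geq G_V(x,y;s)\,G_V(y,z;t),\label{eq:super}\\
G_V(x,y;t)^2&\leq A_V(x;t)\,A_V(y;t).\label{eq:cs}
\end{align}
If $M(\gamma)>0$, then $m_0>0$ almost surely.
\end{prop}

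\begin{proof}
Everything up to \eqref{eq:super} follows from Griffiths' inequalities, time reflection and \eqref{eq:mms} by passing to the limit. Next, $G_V(x,y;t)$ is the inner product of the real vectors $\varphi_x(t)$ and $\varphi_y(t)$, where
\begin{equation}\label{eq:phi}
\varphi_x(t):=e^{-t(H_V-E_V)/2}Z_x\psi_V.
\end{equation}
This gives \eqref{eq:cs}. Finally, if $M(\gamma)>0$, then by ergodicity some $m_y$ is positive almost surely. Griffiths' inequalities give $m_0\geq G(0,y;0)m_y$, and $G(0,y;0)>0$ by \eqref{eq:super} and \eqref{eq:small} below.
\end{proof}

Diagonalizing the systems with one and two spins and using monotonicity in $V$, we get for $x\in V$ and $e=\{u,v\}\subset V$
\begin{equation}\label{eq:small}
A_V(x;t)\geq e^{-2\gamma h_xt},\qquad
G_V(u,v;0)\geq\frac{J_e}{\sqrt{J_e^2+\gamma^2(h_u+h_v)^2}}.
\end{equation}
Define
\[
D_V(x,y):=-\log G_V(x,y;0),\qquad\rho_\gamma(R):=\max_{x,y\in B_R}\bigl(-\log G(x,y;0)\bigr).
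\]
By \eqref{eq:super}, $D_V$ satisfies the triangle inequality, and
\begin{equation}\label{eq:transfer}
A_V(y;t)\geq e^{-2D_V(x,y)}A_V(x;t).
\end{equation}
By \eqref{eq:small}, the $D_V$-distance across $e=\{u,v\}\subset V$ is at most
\[
\zeta_e:=\log\bigl(1+\gamma(h_u+h_v)/J_e\bigr),
\]
which has moments of all orders. We have $\rho_\gamma(R)\leq 2dR\max_{e\subset B_R}\zeta_e$. Bounding the maximum with the moment of order $24d$ yields
\begin{equation}\label{eq:trivial}
\E[\rho_\gamma(R)]\leq CR^{25/24},
\end{equation}
uniformly for $\gamma$ in a bounded set. Here and below, $C$ is a finite constant that may change from line to line.

\section{Proofs of Theorems \ref{thm:crit} and \ref{thm:decay}}

The proof of Theorem~\ref{thm:crit} follows the strategy of \cite{ADS,Bj}: we superimpose a plus current and a free current, and count trifurcations as in Burton and Keane \cite{BK}. All modifications are made along one time line, which keeps their cost bounded as $\eps\to0$.

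\begin{proof}[Proof of Theorem \ref{thm:crit}]
If $0\in V'\subset V$, freezing the spins outside $V'$ shows that $A_V(0;t)$ is at most the corresponding autocorrelation for $H_{V'}^+$. The latter tends to $(m_0^{V'})^2$ as $t\to\infty$. This gives the upper bound.

For the lower bound, fix $t>0$. We first show that for every environment and every finite $V$,
\begin{equation}\label{eq:bk}
\sum_{x\in V}e^{-12\gamma h_xt}\bigl(m_x^4-6A(x;t)\bigr)_+\leq4t\sum_{x\in V}b_x^V.
\end{equation}
Take $\eps=t/q$ and $\ell=4q\nu$ with integers $q,\nu\geq2$, so that $\beta=4t\nu$. Represent the field of $\av\cdot^+$ by edges of coupling $\eps b_x^V$ to an extra vertex $g$.

A \emph{current} $\nn$ assigns a nonnegative integer to each edge. Its weight is the product over the edges of $K^{\nn(e)}/\nn(e)!$, where $K$ is the coupling of $e$. Its \emph{sources} are the vertices at which the total current is odd. For $S\subset\VV$ of even size, let $\mu^S$ be the measure given by the product of the weights on pairs $(\nn_1,\nn_2)$, where $\nn_1$ is a current on $\VV\cup\{g\}$ with source set $S$ and $\nn_2$ is a current on $\VV$ without sources. Normalize all these measures by the constant that makes $\mu^\emptyset$ a probability measure. Then $\mu^S$ has total mass $\av{\sigma_S}^+$.

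Call an edge of $\VV$ \emph{open} if $\nn_1+\nn_2>0$ on it. Clusters and connections refer to open edges of $\VV$, and never pass through $g$. Call a vertex an \emph{exit} if $\nn_1>0$ on its edge to $g$. The switching lemma \cite[Lemma 2.2]{ADS} gives, for distinct $a,b\in S$,
\begin{equation}\label{eq:switch}
\mu^S[\,a\text{ and }b\text{ are connected}\,]=\av{\sigma_a\sigma_b}\av{\sigma_{S\setminus\{a,b\}}}^+.
\end{equation}

Consider a segment $I=\{x\}\times\{i,\ldots,i+3q\}$, and let $S=\{(x,i+jq):0\leq j\leq3\}$. Let $F_I$ be the event that, after the edges of $I$ are deleted, at least three clusters contain both a vertex of $I$ and an exit. Suppose that the four points of $S$ lie in distinct clusters. Each of these clusters contains exactly one source of $\nn_1$, so by parity it contains an exit. Following a path from the source to that exit after its last visit to $I$, we see that $F_I$ occurs. By \eqref{eq:switch}, \eqref{eq:mms} and Griffiths' inequalities,
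\begin{equation}\label{eq:FI}
\mu^S[F_I]\geq\bigl(\av{\sigma_{x,0}}^+\bigr)^4-6\av{\sigma_{x,0}\sigma_{x,q}}.
\end{equation}

The event $F_I$ depends only on the currents off $I$. Given these, the sources determine the parities of both currents on $I$. If the currents off $I$ are compatible with the source set $S$, they are also compatible with the empty source set: reverse the parity of $\nn_1$ on the first and last thirds of $I$. For prescribed parities, the total weight of an edge of $I$ is at most $\cosh^2K_x$, and its total weight when required to be open is at least $\sinh^2K_x$. Therefore
\begin{equation}\label{eq:surgery}
\mu^\emptyset[\,F_I,\text{ all edges of $I$ are open}\,]\geq(\tanh K_x)^{6q}\mu^S[F_I]=e^{-12\gamma h_xt}\mu^S[F_I].
\end{equation}

Place $\nu$ disjoint segments on each time line, and call a segment a \emph{trifurcation} if the event on the left of \eqref{eq:surgery} occurs. We claim that there are at most as many trifurcations as exits. Take a spanning forest of the open graph that contains the edges of all trifurcations, and attach a new leaf to each exit. For a trifurcation $I$, choose three exits witnessing $F_I$ and consider the tripod that joins their leaves in the forest. The path between any two of these leaves uses an edge of $I$, so at least two legs contain an edge of $I$. As $I$ is connected in the forest, it contains the center of the tripod. Thus, in the union of the paths between new leaves, each trifurcation contains a vertex of degree at least three. A forest has at least as many leaves as such vertices, which proves the claim.

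Under $\mu^\emptyset$, the mean of $\nn_1$ on an edge is the coupling times the correlation of the endpoints. So the mean number of exits is at most $\beta\sum_xb_x^V$. Combine this with \eqref{eq:FI} and \eqref{eq:surgery}, divide by $\nu$ and pass to the limit. Since $m_x^V\geq m_x$ and $A_V\leq A$, we obtain \eqref{eq:bk}.

Choose $\bar J$ with $\P[J_e>\bar J]<1/(2d)$, so that the components formed by the edges with $J_e>\bar J$ have finite mean size. Apply \eqref{eq:bk} with $V$ the union of the components that meet $B_R$. An edge leaving $V$ has coupling at most $\bar J$, and it starts in a component meeting $B_R\setminus B_{R-1}$. So the right side has mean $O(R^{d-1})$. Dividing by $|B_R|$ and using stationarity, we get $m_0^4\leq6A(0;t)$ almost surely. Now let $t\to\infty$.
\end{proof}

For Theorem~\ref{thm:decay} we need four lemmas. Write
\[
\partial_x:=-h_x\frac{\partial}{\partial h_x}.
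\]
The first lemma bounds the influence of a single field from below. It is a version, in the time direction, of the bound of Lebowitz and Pfister \cite{LP} on the derivative of the surface tension.

\begin{lemma}\label{lem:infl}
For $x,y\in V$ and $t>0$,
\[
\partial_xA_V(y;t)\geq G_V(x,y;t)\bigl(G_V(x,y;0)-G_V(x,y;t)\bigr).
\]
\end{lemma}

\begin{proof}
Let $q=\lfloor t/\eps\rfloor\leq\ell/2$ and $c_i=\av{\sigma_{y,0}\sigma_{x,i}}$. The derivative of $\av{\sigma_{y,0}\sigma_{y,q}}$ in $K_x$ is a sum of nonnegative covariances, one for each edge of the time line at $x$. Keep the edges between times $0$ and $q$, and apply \eqref{eq:gin} with $a=(y,0)$, $b=(y,q)$, $u=(x,i)$ and $v=(x,i+1)$. Using \eqref{eq:mms},
\begin{align*}
\frac{\partial}{\partial K_x}\av{\sigma_{y,0}\sigma_{y,q}}
&\geq\sum_{i=0}^{q-1}(c_ic_{q-i-1}-c_{i+1}c_{q-i})\\
&=\sum_{i=0}^{q-1}\bigl[(c_i-c_{i+1})c_{q-i}+c_i(c_{q-i-1}-c_{q-i})\bigr]\geq2c_q(c_0-c_q).
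\end{align*}
Also $\partial_xK_x=\eps\gamma h_x/\sinh(2\eps\gamma h_x)\to1/2$. Integrate over $\log h_x$ in a compact interval, pass to the limit and differentiate.
\end{proof}

The next two lemmas say that the vectors \eqref{eq:phi} at nearby sites are almost parallel when $t$ is large, unless they are very short. For $e=\{u,v\}\subset V$, let
\[
W_V(e;t):=A_V(u;t)A_V(v;t)-G_V(u,v;t)^2.
\]
This is the Gram determinant of $\varphi_u(t)$ and $\varphi_v(t)$. Their Gram matrix decreases with $t$ as a quadratic form, so $W_V(e;t)$ is nonincreasing in $t$.

\begin{lemma}\label{lem:gram}
For each $p\geq1$ there is $C_p$, independent of $V$, $e$ and $\gamma$, such that
\[
\P[\,W_V(e;t)>t^{-1/2}\,]\leq C_p(\log t)^{-p},\qquad t\geq2.
\]
\end{lemma}

\begin{proof}
Differentiate $\av{\sigma_{u,0}\sigma_{v,0}}$ in $J_e$, and apply \eqref{eq:gin} to the vertices $(u,0)$, $(v,0)$, $(u,i)$, $(v,i)$ for $0\leq i<t/\eps$. Passing to the limit as in the previous proof gives
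\[
\frac{\partial}{\partial J_e}G_V(u,v;0)\geq\int_0^tW_V(e;s)\,ds\geq t\,W_V(e;t).
\]
As a function of $\log J_e$, the quantity $G_V(u,v;0)$ is nondecreasing with values in $[0,1]$. Since $\log J_e$ has density at most $\kappa$, it follows that $\E[J_eW_V(e;t)]\leq\kappa/t$. The probability in the lemma is therefore at most $\P[J_e<t^{-1/4}]+\kappa t^{-1/4}$, and the moment assumption finishes the proof.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $B\subset V$ be a box, and suppose that $A_V(u;t)\geq a>0$ for all $u\in B$. Then for $x,y\in B$,
\[
G_V(x,y;t)\geq\sqrt{A_V(x;t)A_V(y;t)}\,\Bigl(1-\frac1a\sum_{e\subset B}\sqrt{W_V(e;t)}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\alpha(u,v)\in[0,\pi/2]$ be the angle between $\varphi_u(t)$ and $\varphi_v(t)$. For an edge $e=\{u,v\}\subset B$ we have $\frac2\pi\alpha(u,v)\leq\sin\alpha(u,v)\leq\sqrt{W_V(e;t)}/a$. Add these bounds along a path from $x$ to $y$, using the triangle inequality for angles. Then apply $\cos\alpha\geq1-\frac2\pi\alpha$, which holds on $[0,\pi/2]$.
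\end{proof}

The last lemma bounds the total influence from above. It is the square root bound that underlies \cite{CCFS} and \cite{AW}. Let $F$ be the distribution function of $\log h_x$, and put
\[
U_x:=F(\log h_x),\qquad w_x:=U_x(1-U_x).
\]
The variables $U_x$ are independent and uniform on $[0,1]$.

\begin{lemma}\label{lem:score}
Let $f$ be a smooth function of finitely many couplings and fields, with values in $[0,1]$ and nonincreasing in each field. Then for every finite set $B$,
\[
\sum_{x\in B}\E[w_x\,\partial_xf]\leq\kappa\sqrt{|B|}.
\]
\end{lemma}

\begin{proof}
Fix all variables except $l=\log h_x$. The function $\chi=F(1-F)$ is Lipschitz and vanishes at $\pm\infty$, and $\partial_xf=-\partial f/\partial l\geq0$. Hence
\[
\int\chi\,(\partial_xf)\,F'\,dl\leq\kappa\int\chi\,\partial_xf\,dl=\kappa\int(1-2F)f\,F'\,dl.
\]
So the sum is at most $\kappa\,\E[f\sum_{x\in B}(1-2U_x)]$. The variables $1-2U_x$ are independent and centered, and we conclude by the Cauchy--Schwarz inequality.
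\end{proof}

We measure the order present at time $t$, and its loss from one scale to the next, by
\[
Q_\gamma(t):=\E[w_0A(0;t)^2],\qquad L_n(\gamma):=Q_\gamma(2^n)-Q_\gamma(2^{2n}).
\]
For finite $t$, the function $\gamma\mapsto Q_\gamma(t)$ is a supremum over $V$ of continuous nonincreasing functions, so it is right-continuous. By Theorem~\ref{thm:crit},
\begin{equation}\label{eq:QM}
Q_\gamma(\infty)=0\quad\iff\quad M(\gamma)=0.
\end{equation}
The following estimate is the center of the argument. Its second part is needed only for $d=2$.

\begin{prop}\label{prop:loss}
There is $C$, depending only on $d$ and the law of the disorder, with the following property. Let $n\geq2$ and $1\leq R\leq n^2$ be integers, and put $N=|B_R|$. Then for all $\gamma>0$ and $0<\delta\leq1$,
\begin{align}
L_n(\gamma)&\leq C\Bigl(\frac{1+\E[\rho_\gamma(R)]}{n}+\frac{n\log N}{\sqrt N}\Bigr),\label{eq:loss1}\\
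\frac1\delta\int_0^\delta L_n(\gamma e^s)\,ds&\leq C\Bigl(\frac{1+\E[\rho_{\gamma e^\delta}(R)]}{n}+\frac{n\log N}{\delta N}\Bigr).\label{eq:loss2}
\end{align}
\end{prop}

\begin{proof}
Let $B=B_R$, and fix a finite $V\supset B$. Write $a_x(t)=\sqrt{A_V(x;t)}$ and $\rho^V=\max_{x,y\in B}D_V(x,y)$. Let $\mathcal G$ be the event that
\[
e^{2\rho^V}\leq2^{n/8}\qquad\text{and}\qquad W_V(e;2^n)\leq2^{-n/2}\ \text{ for all }e\subset B.
\]
By Markov's inequality and Lemma~\ref{lem:gram} with $p=2d+1$,
\[
\P[\mathcal G^c]\leq C(1+\E[\rho^V])/n.
\]
By \eqref{eq:transfer}, $A_V(u;t)\geq e^{-2\rho^V}a_x(t)a_y(t)$ for all $u,x,y\in B$. So on $\mathcal G$, Lemma~\ref{lem:angle} and \eqref{eq:cs} give, for all $t\geq2^n$ and $x,y\in B$,
\begin{equation}\label{eq:rank}
a_x(t)a_y(t)-\eta\leq G_V(x,y;t)\leq a_x(t)a_y(t),\qquad\eta:=dN2^{-n/8}.
\end{equation}

Let $t=2^j$ with $n<j\leq2n$, and put
\[
Y_{x,j}:=A_V(x;t/2)^2-A_V(x;t)^2,\qquad S_j:=\sum_{y\in B}A_V(y;t).
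\]
From \eqref{eq:super} we have $a_x(t/2)^2\leq a_x(t)$. It follows that
\begin{equation}\label{eq:Y}
0\leq Y_{x,j}\leq A_V(x;t),\qquad Y_{x,j}\leq4a_x(t)\bigl(a_x(t/2)-a_x(t)\bigr).
\end{equation}
On $\mathcal G$, Lemma~\ref{lem:infl}, \eqref{eq:rank} and \eqref{eq:Y} yield
\begin{align*}
\partial_xA_V(y;t)&\geq G_V(x,y;t)\bigl(G_V(x,y;t/2)-G_V(x,y;t)\bigr)\\
&\geq a_x(t)a_y(t)\bigl(a_x(t/2)a_y(t/2)-a_x(t)a_y(t)\bigr)-2\eta\\
&\geq\tfrac14A_V(y;t)\,Y_{x,j}-2\eta.
\end{align*}
Sum over $y\in B$ and set $f_j:=\log(1+S_j)$. Then
\[
4\,\partial_xf_j\geq Y_{x,j}-\frac{Y_{x,j}}{1+S_j}-8N\eta.
\]
Since $\sum_{x\in B}Y_{x,j}\leq S_j$ and $w_x\leq1$, we obtain on $\mathcal G$
\[
\sum_{x\in B}w_xY_{x,j}\leq1+8N^2\eta+4\sum_{x\in B}w_x\,\partial_xf_j.
\]
Off $\mathcal G$ we use only that $\sum_jY_{x,j}\leq1$ and $\partial_xf_j\geq0$. As $nN\eta\leq C/n$, summing over $j$ and taking expectations gives
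\begin{equation}\label{eq:master}
\begin{split}
&\frac1N\sum_{x\in B}\E\bigl[w_x\bigl(A_V(x;2^n)^2-A_V(x;2^{2n})^2\bigr)\bigr]\\
&\qquad\leq C\,\frac{1+\E[\rho^V]}n+\frac nN+\frac4N\sum_{j=n+1}^{2n}\sum_{x\in B}\E[w_x\,\partial_xf_j].
\end{split}
\end{equation}
As $V\uparrow\Zd$, the left side tends to $L_n(\gamma)$ by stationarity, and $\E[\rho^V]$ decreases to $\E[\rho_\gamma(R)]$.

We have $0\leq f_j\leq\log(1+N)$. By Lemma~\ref{lem:score}, the inner sum on the right of \eqref{eq:master} is at most $\kappa\sqrt N\log(1+N)$. This proves \eqref{eq:loss1}. For \eqref{eq:loss2}, note instead that
\[
\sum_{x\in B}w_x\,\partial_xf_j\leq\sum_{x\in V}\partial_xf_j=-\frac{\partial f_j}{\partial\log\gamma}.
\]
The integral of this over any interval of $\log\gamma$ is at most $\log(1+N)$. Integrate \eqref{eq:master}, use that $\rho^V$ increases with $\gamma$, and let $V\uparrow\Zd$.
\end{proof}

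\begin{proof}[Proof of Theorem \ref{thm:decay}]
Apply \eqref{eq:loss1} with $R=\lceil n^{4/5}\rceil$. Since $d\geq3$, we have $\sqrt N\geq n^{6/5}$. Together with \eqref{eq:trivial} this gives $L_n(\gamma)\leq Cn^{-1/6}$, uniformly for $\gamma\leq2\gamma_c$. Summing over $n,2n,4n,\ldots$, we get
\[
Q_\gamma(2^n)-Q_\gamma(\infty)\leq Cn^{-1/6}.
\]
For $\gamma>\gamma_c$ the second term vanishes by \eqref{eq:QM}. Letting $\gamma\downarrow\gamma_c$ gives
\begin{equation}\label{eq:Qc}
Q_{\gamma_c}(2^n)\leq Cn^{-1/6}.
\end{equation}

To remove the weight, observe that $\P[w_x<s]\leq4s$. So a random variable $\xi\in[0,1]$ satisfies $\E[\xi]\leq4s+(\E[w_x\xi^p]/s)^{1/p}$ for all $s>0$ and $p\geq1$. Choosing $s=\E[w_x\xi^p]^{1/(p+1)}$, we find
\begin{equation}\label{eq:weight}
\E[\xi]\leq5\,\E[w_x\xi^p]^{1/(p+1)}.
\end{equation}
With $p=2$, \eqref{eq:Qc} and monotonicity in $t$ prove the first bound.

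For the second bound, let $R$ be arbitrary, $N=|B_R|$, $\gamma=\gamma_c$ and
\[
\Psi(t):=\frac1{N^2}\sum_{x,y\in B_R}\E[w_xG(x,y;t)^4].
\]
By \eqref{eq:super} and \eqref{eq:cs}, $G_V(x,y;t)\geq G_V(x,y;t/2)A_V(y;t/2)\geq G_V(x,y;t/2)^3$. Lemma~\ref{lem:infl} then gives
\[
G_V(x,y;t/2)^4-G_V(x,y;t)^4\leq4\,\partial_xA_V(y;t).
\]
Apply Lemma~\ref{lem:score} to $f=N^{-1}\sum_{y\in B_R}A_V(y;t)$ and let $V\uparrow\Zd$. This shows that $\Psi(t/2)-\Psi(t)\leq4\kappa/\sqrt N$ for all $t>0$. Moreover $\Psi(2^n)\leq Q_{\gamma_c}(2^n)$ by \eqref{eq:cs}. By \eqref{eq:super}, \eqref{eq:small} and (A),
\[
\Psi(0)-\Psi(2^{-n})\leq\E\bigl[1-\exp(-8\gamma_ch_02^{-n})\bigr]\leq C/n.
\]
Taking $n=\lceil N^{1/4}\rceil$, we conclude that
\[
\Psi(0)\leq Cn^{-1/6}+8\kappa n/\sqrt N\leq CN^{-1/24}.
\]
Now use \eqref{eq:weight} with $p=4$, Jensen's inequality and $N\geq R^3$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

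If the theorem fails at $\gamma$, then $\gamma=\gamma_c$ and $M(\gamma_c)>0$. For $d\geq3$ this contradicts Theorems~\ref{thm:crit} and \ref{thm:decay}. For the rest of the paper we therefore take $d=2$ and fix $\gamma_0$ with $M(\gamma_0)>0$. Up to and including Lemma~\ref{lem:moment}, the parameter is $\gamma_0$.

In two dimensions \eqref{eq:loss1} is useful only when $R$ is larger than $n$, so we need a sublinear bound on $\rho_\gamma(R)$. Following Bezuidenhout and Grimmett \cite{BG}, we observe that order must leave a space-time box either through the top or through the sides, and we use positive correlations to find one alternative that is very likely. Both alternatives will imply that $D$-distances grow slowly.

Write $|z|$ for the maximum norm. Fix an even integer $k\geq4$. For an integer $r\geq1$ and a real $s\geq\sqrt r$, put $R=kr$ and $T=e^{16s}$, and define
\begin{align*}
\Top&:=\{\,A_{B_R}(0;T)\geq e^{-s}\,\},\\
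\Side(z)&:=\{\,D_{B_{|z|}}(0,u)\leq32s\ \text{ for some }u\in B_{|z|}\cap(z+B_r)\,\}.
\end{align*}

\begin{lemma}\label{lem:fstc}
There is a function $\eta_k(r)$, tending to $0$ as $r\to\infty$, such that for every $s\geq\sqrt r$ at least one of the following holds:
\begin{itemize}
\item[(a)] $\P[\Top]\geq1-\eta_k(r)$;
\item[(b)] for each $1\leq i\leq k/2$ there is an integer $j$ with $|j|\leq i$ such that $\P[\Side((ir,jr))]\geq1-\eta_k(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V=B_{ir}$ and $q=\lfloor T/\eps\rfloor$. In the plus model on $\VV$, freeze all spins outside $V\times\{-q,\ldots,q\}$ to $+1$ and apply \eqref{eq:ghs}. The field at $(u,l)$ is $\eps b_u^V$ for $|l|<q$, and for $l=\pm q$ we bound the coefficient by $1$. The zero field correlations in this region are at most those in $\VV$. Using \eqref{eq:mms} and passing to the limit,
\begin{equation}\label{eq:SL}
m_0\leq m_0^V\leq2T\sum_{u\in V}b_u^V\,G_V(0,u;0)+2\sum_{u\in V}G_V(0,u;T).
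\end{equation}

There are $8i\leq4k$ points $z\in r\Z^2$ with $|z|=ir$. Suppose that $\Top$ fails and that $\Side(z)$ fails for all of them. Then $G_V(0,u;0)\leq T^{-2}$ whenever $b_u^V>0$. Also $G_V(0,u;T)\leq e^{-s/2}$ for all $u\in V$, by \eqref{eq:cs}. So \eqref{eq:SL} gives
\[
m_0\leq\xi_r:=2e^{-16\sqrt r}\sum_{e\subset B_R}J_e+2|B_R|e^{-\sqrt r/2}.
\]
By (A), $\xi_r\to0$ in probability. Since $m_0>0$ almost surely, $\P[m_0\leq\xi_r]\to0$.

The $8i+1$ events under consideration are increasing in the independent variables $J_e$ and $-h_x$. By Harris' inequality \cite{Harris}, the product of their failure probabilities is at most $\P[m_0\leq\xi_r]$. Hence one of them fails with probability at most $\eta_k(r):=\P[m_0\leq\xi_r]^{1/(4k+1)}$. If (a) is false, this event is some $\Side(z)$, and by lattice symmetry we may take $z=(ir,jr)$.
\end{proof}

We next introduce a local version of $\rho$. Let
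\[
\Delta_z(r):=\max_{x,y\in z+B_r}D_{z+B_{3r}}(x,y),\qquad
\mathcal Z:=r\Z^2\cap B_{2R},\qquad\Delta^*:=\max_{z\in\mathcal Z}\Delta_z(r).
\]
Note that $z+B_{3r}\subset B_{3R}$ for $z\in\mathcal Z$, and that $\Delta_z(r)$ and $\Delta_{z'}(r)$ are independent when $|z-z'|\geq7r$. What matters in the next lemma is that the factor $300$ does not depend on $k$.

\begin{lemma}\label{lem:step}
For fixed $k$,
\[
\lim_{r\to\infty}\ \sup_{s\geq\sqrt r}\P[\,\Delta^*\leq s,\ \Delta_0(kr)>300s\,]=0.
\]
\end{lemma}

\begin{proof}
Let $V=B_{3R}$. We call an event \emph{likely} if its probability tends to one as $r\to\infty$, uniformly over the values of $s$ in the case under consideration.

Suppose that (a) holds in Lemma~\ref{lem:fstc}. By a union bound, it is likely that the translates of $\Top$ by all points of $r\Z^2\cap B_R$ occur. By Lemma~\ref{lem:gram} with $p=5$, it is likely that $W_V(e;T)\leq e^{-8s}$ for all $e\subset B_R$. If in addition $\Delta^*\leq s$, then \eqref{eq:transfer} gives $A_V(x;T)\geq e^{-3s}$ for all $x\in B_R$. For large $r$ and all $x,y\in B_R$, Lemma~\ref{lem:angle} now gives
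\[
G_V(x,y;0)\geq G_V(x,y;T)\geq e^{-3s}\bigl(1-2|B_R|e^{-s}\bigr)\geq e^{-4s}.
\]
Thus $\Delta_0(R)\leq4s$.

Suppose that (b) holds. Let $z,z''\in2r\Z^2\cap B_R$ with $z''=z+(2ir,0)$ and $1\leq i\leq k/2$. Put $z'=z+(ir,jr)$, with $j$ as in (b). By reflection symmetry, it is likely that both the translate of $\Side(z'-z)$ by $z$ and the translate of $\Side(z''-z')$ by $z'$ occur. The boxes involved lie in $B_{2R}$, and $z',z''\in\mathcal Z$. If also $\Delta^*\leq s$, then
\[
D_V(z,z'')\leq D_V(z,z')+D_V(z',z'')\leq2(32s+s)=66s.
\]
The same applies to vertical displacements, and the number of pairs is bounded in terms of $k$. Every point of $2r\Z^2\cap B_R$ can be reached from the origin by at most two such displacements. Every point of $B_R$ is within distance $r$ of one of these points. So it is likely that $\Delta^*\leq s$ implies $D_V(0,x)\leq133s$ for all $x\in B_R$, and hence $\Delta_0(R)\leq266s$.
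\end{proof}

We now iterate. The idea of combining cheap long crossings with gaps bridged at a smaller scale was used by L.~Chayes \cite{Chayes} in critical first passage percolation. Let $\|\cdot\|_p$ denote the norm in $L^p(\P)$.

\begin{lemma}\label{lem:moment}
There are integers $k,r_0$ and a constant $C$ such that $\|\Delta_0(r)\|_{24}\leq Cr^{4/5}$ for all $r\in\{r_0,r_0k,r_0k^2,\ldots\}$.
\end{lemma}

\begin{proof}
Let $a(r):=\max\{\|\Delta_0(r)\|_{24},\sqrt r\}$, which is finite by \eqref{eq:small}. Define
\[
\Delta^{**}:=\max\bigl\{\,\min(\Delta_z(r),\Delta_{z'}(r)):\:z,z'\in\mathcal Z,\ |z-z'|\geq7r\,\bigr\}.
\]
Since $|\mathcal Z|\leq25k^2$, independence gives
\begin{equation}\label{eq:stars}
\E[(\Delta^*)^{24}]\leq25k^2a(r)^{24},\qquad\E[(\Delta^{**})^{48}]\leq(25k^2)^2a(r)^{48}.
\end{equation}
For $x,y\in B_R$, the distance $D_{B_{3R}}(x,y)$ is at most the sum of $\Delta_z(r)$ along a self-avoiding path of at most $5k$ points in $r\Z^2\cap B_R$. At most $13^2$ of these points are at distance less than $7r$ from a given point where $\Delta^*$ is attained. All the others have $\Delta_z(r)\leq\Delta^{**}$. Hence
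\begin{equation}\label{eq:crude}
\Delta_0(kr)\leq169\Delta^*+5k\Delta^{**}.
\end{equation}

Take $s=k^{3/4}a(r)$. By \eqref{eq:stars}, $\P[\Delta^*>s]\leq25k^{-16}$. By Lemma~\ref{lem:step}, there is $r_0=r_0(k)$ such that
\[
\P[\,\Delta_0(kr)>300s\,]\leq26k^{-16},\qquad r\geq r_0.
\]
On this exceptional event we use \eqref{eq:crude}. By \eqref{eq:stars} and the Cauchy--Schwarz inequality,
\begin{align*}
\|\Delta_0(kr)\|_{24}&\leq300s+169\|\Delta^*\|_{24}+5k\|\Delta^{**}\|_{48}(26k^{-16})^{1/48}\\
&\leq C_0\bigl(k^{3/4}+k^{1/12}+k^{1+1/12-1/3}\bigr)a(r)\leq3C_0k^{3/4}a(r),
\end{align*}
where $C_0$ is an absolute constant. Choose $k$ even and so large that $3C_0k^{3/4}\leq k^{4/5}$. Then $a(kr)\leq k^{4/5}a(r)$ for $r\geq r_0$, and the lemma follows.
\end{proof}

Because $\Delta_0(r)$ depends on a finite box only, this bound persists when $\gamma$ is increased slightly.

\begin{lemma}\label{lem:shift}
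There is $C$ such that for all $0<\delta\leq1$, $\gamma\leq\gamma_0e^\delta$ and $R\geq1$,
\[
\E[\rho_\gamma(R)]\leq C\bigl(R^{4/5}+\delta^{1/50}R\bigr).
\]
\end{lemma}

\begin{proof}
Let $r$ be the largest scale in Lemma~\ref{lem:moment} with $r\leq r_0\min(R,\delta^{-1/10})$. Then $r$ is comparable to $\min(R,\delta^{-1/10})$. Let $U_x'$ be the fractional part of $U_x+\kappa\delta$, and define $h_x'$ by $\log h_x'=\sup\{l:F(l)\leq U_x'\}$. The fields $h'$ have the same law as $h$. Since $F$ is $\kappa$-Lipschitz, $h_x'\geq e^\delta h_x$ whenever $U_x+\kappa\delta<1$.

Outside an event of probability at most $C\delta r^2$, we thus have $\gamma h_x\leq\gamma_0h_x'$ for all $x\in B_{3r}$. In that case $\Delta_0(r)$ at parameter $\gamma$ is at most its value at parameter $\gamma_0$ with the fields $h'$. In any case $\Delta_0(r)\leq\sum_{e\subset B_r}\zeta_e$, so $\|\Delta_0(r)\|_4\leq Cr^2$. Hence, at parameter $\gamma$,
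\[
\|\Delta_0(r)\|_2\leq Cr^{4/5}+Cr^2(\delta r^2)^{1/4}\leq Cr^{4/5}.
\]

Let $\nu=\lceil R/r\rceil$, and consider the $4\nu+2$ rows and columns of $r\Z^2\cap B_{\nu r}$. The sum of $\Delta_z(r)$ along one of them has mean at most $C\nu r^{4/5}$. By the finite range of dependence, its variance is at most $C\nu r^{8/5}$. The expected maximum of these sums is at most their common mean plus the square root of the sum of their variances, and so at most $C\nu r^{4/5}$. Since $\rho_\gamma(R)$ is at most twice this maximum, $\E[\rho_\gamma(R)]\leq CRr^{-1/5}$. This is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=2$]
We claim that for all $0<\delta\leq1$ and $n\geq2$,
\begin{equation}\label{eq:final}
\frac1\delta\int_0^\delta L_n(\gamma_0e^s)\,ds\leq Cn^{-1/400},
\end{equation}
with $C$ independent of $\delta$ and $n$.

If $n\leq\delta^{-3}$, then $\delta^{1/50}\leq n^{-1/150}$. Apply \eqref{eq:loss1} and Lemma~\ref{lem:shift} with $R=\lceil n^{301/300}\rceil$. For every $\gamma\leq\gamma_0e^\delta$ this gives $L_n(\gamma)\leq Cn^{-1/300}\log n$.

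If $n>\delta^{-3}$, then $1/\delta\leq n^{1/3}$. Apply \eqref{eq:loss2} and \eqref{eq:trivial} with $R=\lceil n^{4/5}\rceil$. The left side of \eqref{eq:final} is then at most $C(n^{-1/6}+n^{-4/15}\log n)$. This proves the claim.

Suppose now that $M(\gamma)=0$ for all $\gamma>\gamma_0$. Sum \eqref{eq:final} over $n,2n,4n,\ldots$ and use \eqref{eq:QM} to get
\[
\frac1\delta\int_0^\delta Q_{\gamma_0e^s}(2^n)\,ds\leq Cn^{-1/400}.
\]
Letting $\delta\downarrow0$, right-continuity gives $Q_{\gamma_0}(2^n)\leq Cn^{-1/400}$. Hence $Q_{\gamma_0}(\infty)=0$, and \eqref{eq:QM} gives $M(\gamma_0)=0$. This contradicts the choice of $\gamma_0$.
\end{proof}

\noindent One question is left open by our method:

\medskip

\noindent Does Theorem~\ref{thm:main} hold for laws with atoms, such as two-valued or diluted couplings?

\medskip

\noindent The density of the couplings is used only in Lemma~\ref{lem:gram}, and that of the fields only through the variables $U_x$. We also expect bounds like those of Theorem~\ref{thm:decay} to hold for $d=2$. Our proof gives no rate there, because Lemma~\ref{lem:fstc} assumes that the magnetization is positive.

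\end{document}
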